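\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\kr}{\mathfrak{r}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hb}{\widehat{b}}
\newcommand{\ov}{\overline}
\newcommand{\var}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

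\begin{document}

\title[Proper moment maps on monotone symplectic orbifolds]
{Proper moment maps on monotone symplectic orbifolds:
compactness of the critical set}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for a Hamiltonian action of a compact connected Lie group
on a monotone symplectic manifold or orbifold with proper moment map, the
norm square of the moment map has compact critical set. As an application,
complete orbifold K\"ahler--Ricci shrinkers of any dimension are
quasi-projective.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}\label{s0}

We show in this article that a noncompact monotone symplectic manifold, or
orbifold, has finite topological type as soon as it carries a proper moment
map. For smooth K\"ahler--Ricci shrinkers, with the action generated by the
soliton vector field, such a finiteness statement is the main step in the
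solution by Sun and Zhang \cite{SZ} of a problem of Conlon, Deruelle and Sun
\cite[\S 7.2]{CDS}. We settle the finiteness question in the symplectic
category, for all compact connected groups, and with orbifold singularities
allowed.

Let $(M,\omega)$ be a connected symplectic orbifold without boundary, of
dimension $2n$. No bound is imposed on the orders of its local groups. Let
$c_1(M)\in H^2(M,\R)$ be the first Chern class of a compatible almost
complex structure.

Let $G$ be a compact connected Lie group with Lie algebra $\kg$, acting on
$(M,\omega)$. For $v\in\kg$, we write $v_M$ for the induced vector field.
We suppose that there is a moment map, that is, an equivariant map
$\mu:M\to\kg^*$ with
\begin{align}\label{0.1}
d\la\mu,v\ra=-i_{v_M}\omega,\qquad v\in\kg .
\end{align}
We fix an invariant scalar product on $\kg\simeq\kg^*$.

\medskip
\noindent{\bf Standing Assumption}. The map $\mu$ is proper, and
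$(M,\omega)$ is \emph{monotone}: for some $\lambda>0$,
\begin{align}\label{0.2}
[\omega]=\lambda\, c_1(M)\quad\text{in } H^2(M,\R).
\end{align}

Properness alone implies that the critical set of $|\mu|^2$ is a countable
union of compact sets, from which $M$ is built by equivariant Morse theory
(cf. \cite{Ki}, \cite{Sa}). In general there are infinitely many of them.
Our main result says that \eqref{0.2} rules this out.

\begin{thm}\label{t0.1}
The critical set of $|\mu|^2$ is compact. Consequently, $M$ is
equivariantly diffeomorphic to the interior of a compact $G$-orbifold with
boundary. In particular, $M$ has finite Betti numbers, finitely many ends,
and finitely many local groups up to isomorphism.
\end{thm}

\begin{rem}\label{t0.2}
The sign in \eqref{0.2} matters. For each $\kappa\leqslant 0$, there are
toric four-manifolds with proper moment map, $c_1=\kappa[\omega]$, and
infinite second Betti number (see Section \ref{s3.3}). Exact symplectic
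manifolds with proper moment map, which correspond to $\lambda=0$, were
classified by Karshon and Ziltener \cite{KZ}.

When $M$ is a smooth K\"ahler--Ricci shrinker and $G$ is a circle close to
the soliton flow, Theorem \ref{t0.1} is due to Sun and Zhang
\cite[\S 3]{SZ}. They note that the semi-free case follows at once from the
identity \eqref{0.3} below. For general weights, they study the reduced
spaces as projective varieties of Fano type and apply Birkar's boundedness
theorem. This method requires an integrable complex structure. In the
symplectic category, even compact monotone manifolds need not be K\"ahler,
and they form unbounded families in high dimension \cite{FP}.
\end{rem}

We will deduce Theorem \ref{t0.1} from a statement on torus actions in which
the moment map is only required to be proper near a cone.

Let $T$ be a torus of dimension $r$, with Lie algebra $\kt$ and lattice
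$\Lambda=\ker(\exp)$. Let $Y$ be a symplectic orbifold, possibly
disconnected, with an action of $T$ and a moment map $\nu:Y\to\kt^*$. For
$y\in Y$, set $\kt_y=\{v\in\kt: v_Y(y)=0\}$, and let
$\sigma_y\in\kt_y^*$ be the sum of the weights of $\kt_y$ on $T_yY$. We
consider the condition
\begin{align}\label{0.3}
\nu(y)|_{\kt_y}=-\sigma_y\quad\text{for all } y\in Y .
\end{align}
If $Y$ is monotone, \eqref{0.3} holds after a normalization
(see Lemma \ref{t3.1}). Let $W(y)$ be the connected component through $y$
of the common zero set of the vector fields $v_Y$, $v\in\kt_y$. The
suborbifolds $W(y)$ are called the \emph{walls} of $Y$.

\begin{thm}\label{t0.3}
Let $\ell_1,\dots,\ell_r\in\Lambda$ be linearly independent, and set
$$\mC=\{x\in\kt^*:\la x,\ell_i\ra\geqslant 0 \text{ for all } i\}.$$
Assume that \eqref{0.3} holds, and that $\nu$ is proper over an open convex
set containing $\{x:\la x,\ell_i\ra\geqslant -1 \text{ for all } i\}$. Then
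only finitely many walls meet $\nu^{-1}(\mC)$.
\end{thm}

When one component of the moment map is proper and bounded below, there is
a quantitative statement. Call $\xi\in\kt$ \emph{generic} if it lies in no
proper rational subspace. The critical set of $\la\nu,\xi\ra$ is then the
fixed point set $Y^T$. To a compact component $F$ of $Y^T$, we attach in
\eqref{1.4} a number $\hb(F)\geqslant 1$. If $Y$ is a manifold, $\hb(F)$ is
the sum of the Betti numbers of $F$.

\begin{thm}\label{t0.4}
Assume that \eqref{0.3} holds, and that $H=\la\nu,\xi\ra$ is proper and
bounded below for some generic $\xi\in\kt$. Then $Y^T$ has finitely many
components $F$, and
\begin{align}\label{0.4}
\sum_F \hb(F)\,H(F)\leqslant 0 .
\end{align}
Equality holds if and only if $Y$ is compact.
\end{thm}

We now turn to solitons. An \emph{orbifold K\"ahler--Ricci shrinker} is a
connected complete K\"ahler orbifold $(X,g,J)$ together with a real
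function $f$ such that
\begin{align}\label{0.5}
\Ric+\nabla^2f=g .
\end{align}
Let $n$ be the complex dimension and $\Scal$ the scalar curvature. We
write the orbifold canonical class as $K_X+\Delta$, where $\Delta$ is the
branch divisor on the underlying normal complex space.

\begin{thm}\label{t0.5}
Let $(X,g,J,f)$ be an orbifold K\"ahler--Ricci shrinker. Then $J\nabla f$
generates the action of a compact torus $T$, and the following hold.

a) The critical set of $f$ is compact, and $X$ has finite topological type.
The components $F$ of the critical set satisfy
\begin{align}\label{0.6}
\sum_F\hb(F)\,\Scal|_F\leqslant 2n\sum_F\hb(F),
\end{align}
with equality if and only if $X$ is compact.

b) The complex space underlying $X$ is a normal quasi-projective variety.
There is a $T$-equivariant projective morphism $\pi:X\to V$ onto a normal
affine variety, with $\pi_*\mO_X=\mO_V$, such that $-(K_X+\Delta)$ is
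$\pi$-ample and $\nabla f$ acts with a positive eigenvalue on every
nonconstant regular $T$-eigenfunction on $V$.
\end{thm}

In the terminology of \cite{SZ}, part b) says that $X$ is a polarized (log)
Fano fibration. It was proved in \cite{SZ} for manifolds, and in \cite{Orb}
for orbifold surfaces with isolated singularities. See also Hallgren and
Zhang \cite{HZ} for work on singular shrinkers and Fano fibrations. Theorem
\ref{t0.5} makes no assumption on the curvature, the entropy or the
singular set. To our knowledge, \eqref{0.6} is new for noncompact manifolds
as well.

Let us describe the proofs, starting with a circle acting on a manifold
$Y$, with $H$ proper and bounded below. Let $b(\cdot)$ denote the sum of the
Betti numbers. For a regular value $x$, consider the rank of the orbifold
cohomology of the reduced space,
$$m(x)=\sum_{g\in S^1}b\big((Y^g\cap H^{-1}(x))/S^1\big).$$
When $x$ crosses a fixed component $F$, this integer changes by
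$\sigma_F\,b(F)$, which equals $-H(F)\,b(F)$ by \eqref{0.3}. Above the level
$0$, it therefore drops at each critical value. As it stays nonnegative, it
can drop only finitely many times.

For a torus of higher rank, the same argument bounds the number of
hyperplane walls crossed by one ray from the origin. This does not suffice,
since different rays meet different walls. We therefore define a
multiplicity function on every wall, of every dimension. The wall-crossing
formulas relating these functions fit together into a conservation law: on
each face of a slightly translated copy of $\mC$, the walls cut out a
weighted graph, and a vertex at height $h$ absorbs an amount of flux at
least $h-1$ when $h>1$. Flux is supplied only by the low vertices and by
the boundary of the face. An induction over the faces then proves
Theorem \ref{t0.3}. To reach a nonabelian group, we multiply $M$ by a flag
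manifold. This moves every critical value into the open Weyl chamber, where
Theorem \ref{t0.3} applies to the symplectic cross-section.

The wall-crossing formula for ordinary Betti numbers, and its recursive use
on all walls, come from Kirwan \cite{Ki} and Metzler \cite{Me}. The
description of the orbifold cohomology of a torus quotient through the
submanifolds $Y^g$ is that of Goldin, Holm and Knutson \cite{GHK}. In
algebraic geometry, a jump proportional to the sum of the weights is
familiar from the derived categories of flips (Kawamata \cite{Ka},
Halpern-Leistner \cite{HL}, Ballard, Favero and Katzarkov \cite{BFK}).

Section \ref{s1} introduces the multiplicities and proves the wall-crossing
formula. Section \ref{s2} contains the conservation law and the proofs of
Theorems \ref{t0.3} and \ref{t0.4}. Theorem \ref{t0.1} is proved in Section
\ref{s3}, and Theorem \ref{t0.5} in Section \ref{s4}.

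\subsection{Notation}\label{s0.1}

Orbifolds are second countable, and $M$, $X$, $Y$ are effective. Given a
symplectic action of a compact group, we choose an invariant compatible
almost complex structure. The unitary frame bundle $P$ is then a manifold,
a unitary group $U$ acts locally freely on it, and the orbifold is $P/U$.
The given action lifts to $P$ and commutes with $U$.

Tangent spaces are taken in uniformizing charts. An element $v\in\kt_y$
acts on the weight space of weight $\alpha\in\kt_y^*$ by
$2\pi\sqrt{-1}\la\alpha,v\ra$. By \eqref{0.1}, the Hessian of
$\la\nu,v\ra$ on this space has the sign of $\la\alpha,v\ra$.

Cohomology has rational coefficients unless otherwise indicated. For a torus
$S$, we denote by $S[N]$ its $N$-torsion subgroup. For a subspace
$\ks\subset\kt$, we denote by $\ks^\perp\subset\kt^*$ its annihilator.

\section{Multiplicities of walls and a wall-crossing formula}\label{s1}

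Here we attach a piecewise constant function to each wall and compute its
jumps. Section \ref{s1.1} collects the elementary properties of walls,
Section \ref{s1.2} defines the functions, and Section \ref{s1.3} gives the
jumps.

Throughout the section, $Y=P/U$ is a Hamiltonian $T$-orbifold whose moment
map $\nu$ is proper over an open convex set $\Omega\subset\kt^*$. Condition
\eqref{0.3} is not assumed. Let $q:P\to Y$ be the projection, and set
$\hT=T\times U$.

\subsection{Walls}\label{s1.1}

A wall $W=W(y)$ is a closed connected $T$-invariant symplectic suborbifold,
and $q^{-1}(W)$ is a submanifold of $P$. The rational subspace
$\ks_W=\kt_y$ consists of the $v\in\kt$ for which $v_Y$ vanishes on $W$. Set
$$d(W)=r-\dim\ks_W .$$
If $y'\in W$, then $W(y')\subset W$. The slice theorem for the action of
$\hT$ on $P$, together with \eqref{0.1}, gives the following facts.
\begin{enumerate}
\item[(W1)] A compact subset of $Y$ meets only finitely many walls.
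\item[(W2)] The image $\nu(W)$ lies in an affine subspace $A_W$ with
direction $\ks_W^\perp$. At $y\in W$, the image of $d(\nu|_W)$ is
$\kt_y^\perp$. Thus $\nu:W\to A_W$ is a submersion at $y$ if and only if
$W(y)=W$.
\item[(W3)] The weights of $\ks_W$ on the normal bundle of $W$ are nonzero
and constant along $W$. The weight space of such a weight $\alpha$ is
tangent to exactly one wall $E\supset W$ with $d(E)=d(W)+1$, and
$\ks_E=\ker\alpha$.
\end{enumerate}
Let $\sigma_W\in\ks_W^*$ be the sum of the normal weights of $W$ in $Y$,
and $\sigma_{W,E}$ the sum of its normal weights in $E$. By (W3),
\begin{align}\label{1.1}
\sigma_W=\sum_{E\supset W,\ d(E)=d(W)+1}\sigma_{W,E}.
\end{align}

Let $p\in q^{-1}(W)$ and $v\in\ks_W$. Since $U$ acts locally freely, the
Lie algebra of the stabilizer $\hT_p$ contains a unique element
$\widehat v(p)$ with $\kt$-component $v$. By uniqueness, $\widehat v(p)$ is
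equivariant in $p$ and is fixed by the adjoint action of $\hT_p$. If
$v\in\Lambda\cap\ks_W$, then $\exp\widehat v(p)$ lies in the finite group
$U_p$. Its eigenvalues are roots of unity depending continuously on $p$, so
they are constant. Hence
$$\Lambda_W=\{v\in\ks_W:\exp\widehat v(p)=1\}$$
is a subgroup of finite index in $\Lambda\cap\ks_W$, independent of $p$. Put
$S_W=\ks_W/\Lambda_W$. We obtain embeddings
$$\iota_p:S_W\longrightarrow\hT_p$$
with central image, equivariant in $p$. If $W(q(p))=W$, the image is the
identity component of $\hT_p$. For walls $W\subset E$, we have
$\Lambda_E=\Lambda_W\cap\ks_E$.

\subsection{The multiplicity function}\label{s1.2}

A point $x\in A_W\cap\Omega$ is \emph{regular for $W$} if $W(y)=W$ for all
$y\in W\cap\nu^{-1}(x)$. This includes the case of an empty fiber. For such
$x$,
$$Z=q^{-1}\big(W\cap\nu^{-1}(x)\big)$$
is a compact $\hT$-manifold. For an integer $N\geqslant 1$, set
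$$I_N(Z)=\{(p,g)\in Z\times\hT:\ gp=p,\ g^N=1\},$$
with $\hT$ acting by conjugation on the second factor. Let $C_g$ be the
centralizer of $g$ in $\hT$. It is the product of $T$ with unitary groups,
so it is connected. We put
\begin{align}\label{1.2}
b_N(Z)=b\big(I_N(Z)/\hT\big)=\sum_{[g],\ g^N=1}b(Z^g/C_g),
\end{align}
where $[g]$ runs over a finite set of conjugacy classes.

We say that $N$ is \emph{admissible} for $Z$ if each connected component of
each $\hT_p$, $p\in Z$, contains an element $g$ with $g^N=1$. Admissible
integers exist because $Z$ has finitely many orbit types, and their
multiples are again admissible.

\begin{defn}\label{t1.1}
The \emph{multiplicity} of $W$ at the regular point $x$ is
\begin{align}\label{1.3}
m_W(x)=N^{-\dim\ks_W}\,b_N(Z),\qquad N\text{ admissible}.
\end{align}
\end{defn}

\begin{lemma}\label{t1.2}
a) The number $m_W(x)$ does not depend on $N$.

b) We have $m_W(x)\geqslant 1$ if $x\in\nu(W)$, and $m_W(x)=0$ otherwise.

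c) The function $m_W$ is locally constant. It is bounded on the regular
points of any compact subset of $\Omega$.
\end{lemma}

\begin{proof}
An element $s\in S_W$ acts on pairs $(p,g)$ with $gp=p$ by
$s\cdot(p,g)=(p,g\,\iota_p(s))$, and this commutes with $\hT$. Let $N$ be
admissible and let $N'$ be a multiple of $N$. Every $g\in\hT_p$ can be
written $g_0\,\iota_p(s)$ with $g_0^N=1$. Therefore $I_{N'}(Z)$ is the
disjoint union of the translates of $I_N(Z)$ by representatives of
$S_W[N']/S_W[N]$. There are $(N'/N)^{\dim\ks_W}$ of them, which proves a).

If $Z\neq\emptyset$, the sets $\{(p,\iota_p(s)):p\in Z\}$, $s\in S_W[N]$,
are nonempty, disjoint, invariant and closed. By the slice theorem they are
also open in $I_N(Z)$. This gives b).

By properness, the regular points form an open set, over which $Z$ is
locally constant up to equivariant diffeomorphism. So $m_W$ is locally
constant. Let $\Omega'$ be an open convex set with compact closure in
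$\Omega$. By (W1), the nonregular points of $A_W\cap\Omega'$ lie in finitely
many proper affine subspaces of $A_W$. The complement of these subspaces is
dense in $A_W\cap\Omega'$ and has finitely many components. Hence $m_W$
takes finitely many values on $\Omega'$, and c) follows.
\end{proof}

The walls with $d(W)=0$ are the components $F$ of $Y^T$. For
$\nu(F)\in\Omega$, we set
\begin{align}\label{1.4}
\hb(F)=[\Lambda:\Lambda_F]\;m_F(\nu(F))\geqslant 1 .
\end{align}
If $Y$ is a manifold, then $\Lambda_F=\Lambda$ and $\hT_p=\iota_p(T)$ for
$p$ over $F$. In this case $I_N(Z)/\hT=F\times T[N]$, so that
$\hb(F)=b(F)$.

\subsection{Crossing a wall}\label{s1.3}

Let $E$ be a wall, and let $[x_-,x_+]\subset A_E\cap\Omega$ be a segment
with direction $e=x_+-x_-$. We assume that all its points are regular for
$E$, except for one interior point $x$. Let $\mW$ be the finite set of walls
$W(y)\neq E$ with $y\in E\cap\nu^{-1}(x)$. We assume moreover that
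\begin{align}\label{1.5}
d(W)=d(E)-1\quad\text{and}\quad e\notin\ks_W^\perp\qquad
\text{for all }W\in\mW .
\end{align}
Then $x$ is regular for each $W\in\mW$, and the sets $W\cap\nu^{-1}(x)$ are
disjoint. For $W\in\mW$, choose $v_{W,E}$ such that
\begin{align}\label{1.6}
\Lambda_W=\Lambda_E\oplus\Z\,v_{W,E},\qquad \la e,v_{W,E}\ra>0 .
\end{align}

\begin{prop}\label{t1.3}
Under these assumptions,
\begin{align}\label{1.7}
m_E(x_+)-m_E(x_-)=\sum_{W\in\mW}\la\sigma_{W,E},v_{W,E}\ra\,m_W(x).
\end{align}
\end{prop}

\begin{proof}
We first compute the jump of each term of \eqref{1.2} by Morse theory, and
then sum over $[g]$.

\emph{Step 1.} By (W2) and \eqref{1.5}, the map $\nu:E\to A_E$ is
transversal to the segment. Thus
$$Z=q^{-1}\big(E\cap\nu^{-1}([x_-,x_+])\big)$$
is a compact $\hT$-manifold, whose boundary consists of the fibers $Z_\pm$
over $x_\pm$. Define $h:Z\to[0,1]$ by $\nu\circ q=x_-+h\,e$. By (W2), the
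critical set of $h$ is the disjoint union of the manifolds
$Z_W=q^{-1}(W\cap\nu^{-1}(x))$, $W\in\mW$.

The normal bundle of $Z_W$ in $Z$ is the pull-back of the normal bundle of
$W$ in $E$. Its weights $\alpha$ are characters of $S_W$ which vanish on
$\ks_E$, so that
$$w_\alpha=\la\alpha,v_{W,E}\ra$$
is a nonzero integer. Write this bundle as $\mN^+\oplus\mN^-$ according to
the sign of $w_\alpha$. Since $h$ is an increasing affine function of
$\la\nu,v_{W,E}\ra$, its Hessian is positive definite on $\mN^+$ and
negative definite on $\mN^-$. So $h$ is an invariant Morse--Bott function.

Fix $g\in\hT$ and write $C=C_g$. The restriction of $h$ to $Z^g$ is again
Morse--Bott. Its critical manifolds are the components $F$ of the $Z_W^g$,
and its positive and negative bundles along $F$ are $(\mN^\pm)^g$. Let
$n_F^\pm$ be their complex ranks.

Let $(Z',\ks)$ be either $(Z_\pm^g,\ks_E)$ or $(F,\ks_W)$. Write
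$T=S\times T'$ with $S=\exp\ks$, and accordingly $C=S\times C'$. The group
$C'$ acts locally freely on $Z'$. The image of $\iota_p$ commutes with $g$
and projects onto $S$, so $S$ acts trivially on $Z'/C'$. Hence
\begin{align}\label{1.8}
H^*_C(Z')\simeq H^*(Z'/C)\otimes H^*(BS).
\end{align}
For $Z'=F$, the component in $H^0(F/C)\otimes H^*(BS)$ of the equivariant
Euler class of $(\mN^\pm)^g$ is a product of nonzero weights. This Euler
class is therefore not a zero divisor. As in Atiyah and Bott
\cite[\S 13]{AB}, it follows that the Thom--Gysin sequences of $h$ and of
$-h$ split into short exact sequences. Writing $P^C$ for the equivariant
Poincar\'e series in a variable $t$, we get
$$P^C(Z_-^g)+\sum_Ft^{2n_F^-}P^C(F)=P^C(Z^g)
=P^C(Z_+^g)+\sum_Ft^{2n_F^+}P^C(F).$$
We insert \eqref{1.8}, multiply by $(1-t^2)^{\dim\ks_E}$, and let $t\to1$.
As $\dim\ks_W=\dim\ks_E+1$, the result is
\begin{align}\label{1.9}
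b(Z_+^g/C)-b(Z_-^g/C)=\sum_F\,(n_F^+-n_F^-)\,b(F/C).
\end{align}

\emph{Step 2.} Let $N_0$ be admissible for $Z_\pm$ and for all the $Z_W$.
Let $N$ be a multiple of all the integers $N_0|w_\alpha|$. Summing
\eqref{1.9} over the classes with $g^N=1$ gives
\begin{align}\label{1.10}
b_N(Z_+)-b_N(Z_-)=\sum_{W\in\mW}\ \sum_{\mathcal F}\,
(n_{\mathcal F}^+-n_{\mathcal F}^-)\,b(\mathcal F),
\end{align}
where $\mathcal F$ runs over the components of $I_N(Z_W)/\hT$. The group
$S_W[N]$ permutes these components by homeomorphisms. In \eqref{1.10}, we
may thus replace $n_{\mathcal F}^+-n_{\mathcal F}^-$ by the mean value of
$n_{s\mathcal F}^+-n_{s\mathcal F}^-$ over $s\in S_W[N]$.

Let $(p,g)$ represent a point of $\mathcal F$, and write
$g=g_0\,\iota_p(s_0)$ with $g_0^{N_0}=1$ and $s_0\in S_W[N]$. Decompose
$\mN^+_p\oplus\mN^-_p$ into common eigenlines of $g_0$ and
$\iota_p(S_W)$. On a line of weight $\alpha$, the group $S_W[N]$ acts
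through a surjection onto the roots of unity of order dividing
$N/|w_\alpha|$. The eigenvalue of $g_0$ is one of these roots, since $N_0$
divides $N/|w_\alpha|$. Hence the proportion of $s\in S_W[N]$ for which
$g\,\iota_p(s)$ acts trivially on the line is $|w_\alpha|/N$. The mean value
in question is therefore
$$\frac1N\sum_\alpha w_\alpha=\frac1N\la\sigma_{W,E},v_{W,E}\ra .$$
So \eqref{1.10} reads
$$b_N(Z_+)-b_N(Z_-)=\frac1N\sum_{W\in\mW}
\la\sigma_{W,E},v_{W,E}\ra\,b_N(Z_W).$$
Dividing by $N^{\dim\ks_E}$, we obtain \eqref{1.7}.
\end{proof}

\section{A finiteness result for torus actions}\label{s2}

We now combine the wall-crossing formulas of different walls. In Section
\ref{s2.1} we derive a balancing identity at a single vertex. It is summed
over all of $\kt^*$ in Section \ref{s2.2}, which proves Theorem \ref{t0.4},
and over a face of a cone in Section \ref{s2.3}. Theorem \ref{t0.3} follows
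in Section \ref{s2.4}. The notation of Section \ref{s1} remains in force.

\subsection{A balancing identity}\label{s2.1}

For a wall $W$ and vectors $u_1,\dots,u_{d(W)}\in\kt$, set
$$[W;u_1,\dots,u_{d(W)}]
=\big|\det(\text{a basis of }\Lambda_W,u_1,\dots,u_{d(W)})\big|,$$
the determinant being taken in a basis of $\Lambda$.

Let $\xi\in\kt$ be generic, and let $\ell$ be a family of $k$ linearly
independent vectors of $\Lambda$, with span $L$. Let $W$ be a wall with
$\kt=\ks_W\oplus L$, and let $\xi_W$ be the $\ks_W$-component of $\xi$.
Then $[W;\ell]$ is a positive integer.

For a wall $E\supset W$ with $d(E)=k+1$, the line $(\ks_E\oplus L)^\perp$
is rational, so $\xi$ does not vanish on it. We orient it by a vector $e$
with $\la e,\xi\ra>0$, and choose $v_{W,E}$ as in \eqref{1.6}.

\begin{lemma}\label{t2.1}
With this notation,
\begin{align}\label{2.1}
\sum_{E\supset W,\ d(E)=k+1}[E;\ell,\xi]\,\la\sigma_{W,E},v_{W,E}\ra
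=[W;\ell]\,\la\sigma_W,\xi_W\ra .
\end{align}
\end{lemma}

\begin{proof}
Write $\xi_W\equiv a\,v_{W,E}$ modulo $\ks_E$. Since
$\la e,\xi\ra=a\la e,v_{W,E}\ra$, we have $a>0$. By \eqref{1.6},
$[E;\ell,\xi]=a\,[W;\ell]$. As $\sigma_{W,E}$ vanishes on $\ks_E$, the term
of $E$ in \eqref{2.1} equals $[W;\ell]\,\la\sigma_{W,E},\xi_W\ra$. It
remains to apply \eqref{1.1}.
\end{proof}

\subsection{Proof of Theorem \ref{t0.4}}\label{s2.2}

Since $H$ is proper, so is $\nu$, and we take $\Omega=\kt^*$. We call
$\la x,\xi\ra$ the \emph{height} of $x\in\kt^*$. Let $R$ be a regular value
of $H$. For a wall $E$ with $d(E)=1$, let $x_E(R)$ be the point of height
$R$ on the line $A_E$.

The function $m_E$ vanishes at heights below $\inf H$. Applying Proposition
\ref{t1.3} at each nonregular point of height less than $R$, we find
$$m_E(x_E(R))=\sum_{F\subset E,\ H(F)<R}
\la\sigma_{F,E},v_{F,E}\ra\,m_F(\nu(F)).$$
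Multiply by $[E;\xi]$ and sum over $E$. By (W1) the sum is finite. Lemma
\ref{t2.1} with $k=0$, together with \eqref{0.3} and \eqref{1.4}, gives
\begin{align}\label{2.2}
-\sum_{H(F)<R}\hb(F)\,H(F)=\sum_{d(E)=1}[E;\xi]\,m_E(x_E(R))\geqslant0 .
\end{align}
In particular, for any $R>0$,
$$\sum_{0<H(F)<R}\hb(F)\,H(F)\leqslant\sum_{H(F)<0}\hb(F)\,|H(F)| .$$
The right-hand side is a finite sum independent of $R$, and
$\hb(F)\geqslant1$. So $H$ is bounded on $Y^T$, which is therefore compact.
For large $R$, \eqref{2.2} gives \eqref{0.4}, with equality if $Y$ is
compact.

Suppose that $Y$ is noncompact. Every wall contains a fixed point, namely a
point where $H$ attains its minimum on the wall. Hence there are finitely
many walls, and one of them is noncompact. Choose such a wall $E$ with
$d(E)$ minimal. Then $d(E)\geqslant1$. For large $R$, the walls of smaller
$d$ lie in $\{H<R\}$. By (W2), the nonempty compact set
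$\nu(E\cap H^{-1}(R))$ is then open in an affine space of dimension
$d(E)-1$. This forces $d(E)=1$. By Lemma \ref{t1.2} b), the inequality in
\eqref{2.2} is strict for large $R$. Theorem \ref{t0.4} is proved.\qed

\subsection{The flux through a face}\label{s2.3}

From here to the end of Section \ref{s2}, the hypotheses are those of
Theorem \ref{t0.3}. Choose $a_1,\dots,a_r>0$ linearly independent over
$\Q$, and set
$$\xi=\sum_ia_i\ell_i,\qquad a=\sum_ia_i .$$
Then $\xi$ is generic. We again call $\la x,\xi\ra$ the height of $x$. The
sets
$$B_R=\{x\in\kt^*:\ \la x,\ell_i\ra\geqslant-1\text{ for all }i,\ \
\la x,\xi\ra\leqslant R\}$$
are compact subsets of $\Omega$, on which the height is at least $-a$.

For $I\subset\{1,\dots,r\}$, let $\ell_I=(\ell_i)_{i\in I}$, and let $L_I$
be its span. Given $\var\in(-1,0)^r$, set
\begin{align*}
A_I&=\{x\in\kt^*:\la x,\ell_i\ra=\var_i\text{ for }i\in I\},\\
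\mC_I&=\{x\in A_I:\la x,\ell_j\ra>\var_j\text{ for }j\notin I\}.
\end{align*}
The $\mC_I$ are the open faces of a translate $\mC^\var$ of $\mC$, and
$\mC\subset\mC^\var\subset\Omega$.

If $0\neq\sum_{i\in I}c_i\ell_i\in\ks_W$, then $A_W$ meets $A_I$ for at
most one value of $\sum_{i\in I}c_i\var_i$. There are countably many walls.
Therefore almost every $\var$ has the following property, which we assume
from now on: for all $W$ and $I$,
\begin{align}\label{2.3}
A_W\cap A_I\neq\emptyset\ \Longrightarrow\ \ks_W\cap L_I=0,\quad
\dim(A_W\cap A_I)=d(W)-|I| .
\end{align}

\begin{defn}\label{t2.2}
An \emph{$I$-vertex} is a pair $(W,x)$, where $W$ is a wall with
$d(W)=|I|$ and $x\in\nu(W)\cap\mC_I$. Its height is the height of $x$. We
denote by $\mathcal V_I(R)$ the set of $I$-vertices of height less than $R$.
\end{defn}

For an $I$-vertex $(W,x)$, \eqref{2.3} shows that $\kt=\ks_W\oplus L_I$,
that $x$ is the only point of $A_W\cap A_I$, and that $x$ is regular for
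$W$. By (W1), the set $\mathcal V_I(R)$ is finite. Let $\xi_{W,I}$ be the
$\ks_W$-component of $\xi$ in this decomposition.

\begin{prop}\label{t2.3}
For every $I$ with $|I|<r$ and every $R$,
\begin{multline}\label{2.4}
\sum_{(W,x)\in\mathcal V_I(R)}[W;\ell_I]\,m_W(x)\,\la x,\xi_{W,I}\ra\\
\leqslant\sum_{j\notin I}\ \sum_{(E,x)\in\mathcal V_{I\cup\{j\}}(R)}
[E;\ell_I,\xi]\,m_E(x).
\end{multline}
\end{prop}

\begin{proof}
Let $E$ be a wall with $d(E)=|I|+1$ such that
$$\gamma_E=A_E\cap\mC_I\cap\{\la\cdot,\xi\ra<R\}$$
is nonempty. By \eqref{2.3}, $\gamma_E$ is a bounded open interval in a
line of rational direction. We orient it by increasing height.

Its lower endpoint $x_0$ lies in a face $\mC_J$ with $J\supsetneq I$. By
\eqref{2.3}, we have $J=I\cup\{j\}$ for some $j$, and $x_0$ is regular for
$E$. Either $m_E(x_0)=0$, or $(E,x_0)\in\mathcal V_J(R)$.

Let $x\in\gamma_E$, and let $y\in E\cap\nu^{-1}(x)$ satisfy $W(y)\neq E$.
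By \eqref{2.3}, $d(W(y))=|I|$. So $(W(y),x)$ is an $I$-vertex, and
\eqref{1.5} holds. Conversely, each $(W,x)\in\mathcal V_I(R)$ with
$W\subset E$ arises in this way. We apply Proposition \ref{t1.3} at these
finitely many points. Since $m_E\geqslant0$ near the upper end of
$\gamma_E$, we get
$$\sum_{(W,x)\in\mathcal V_I(R),\ W\subset E}
\la\sigma_{W,E},v_{W,E}\ra\,m_W(x)\geqslant-m_E(x_0).$$

Multiply this by $[E;\ell_I,\xi]$ and sum over $E$. Only finitely many
terms are nonzero. For $(W,x)\in\mathcal V_I(R)$, every wall $E\supset W$
with $d(E)=|I|+1$ occurs in the sum, because $x\in\gamma_E$. By Lemma
\ref{t2.1} and \eqref{0.3}, the total coefficient of $m_W(x)$ is
$$[W;\ell_I]\,\la\sigma_W,\xi_{W,I}\ra=-[W;\ell_I]\,\la x,\xi_{W,I}\ra .$$
This yields \eqref{2.4}.
\end{proof}

\subsection{Proof of Theorem \ref{t0.3}}\label{s2.4}

For a wall $W$, let $c_W$ be the largest of the numbers $[W;\ell_I]$ with
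$|I|=d(W)$ and $[W;\ell_I,\xi]$ with $|I|=d(W)-1$. Set
$$\Gamma(R)=\sum_{W\cap\,\nu^{-1}(B_R)\neq\emptyset}c_W\,\sup_{B_R}m_W ,$$
where the supremum is over regular points, and is zero if there are none.
By (W1) and Lemma \ref{t1.2} c), $\Gamma(R)$ is finite. Define
\begin{align}\label{2.5}
R_r=0,\qquad R_k=1+(a+1)\,\Gamma(1)+r\,\Gamma(R_{k+1})\quad(0\leqslant k<r).
\end{align}
These numbers do not depend on $\var$.

\begin{lemma}\label{t2.4}
For every $R$, there is $\var\in(-1,0)^r$ satisfying \eqref{2.3} such that,
for all $I$, the elements of $\mathcal V_I(R)$ have height at most $R_{|I|}$.
\end{lemma}

\begin{proof}
There are finitely many pairs $(W,I)$ such that $W$ meets $\nu^{-1}(B_R)$
and $\kt=\ks_W\oplus L_I$. For each of them $\xi-\xi_{W,I}\in L_I$, so its
value on $A_I$ is a fixed linear function of $\var$. We choose $\var$
satisfying \eqref{2.3}, and so small that
\begin{align}\label{2.6}
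\la x,\xi_{W,I}\ra\geqslant\la x,\xi\ra-1\qquad
\text{for all }I\text{ and all }(W,x)\in\mathcal V_I(R).
\end{align}

We argue by descending induction on $k=|I|$. For $k=r$, the face $\mC_I$
is a point of negative height. Let $k<r$, and assume the assertion for
$k+1$. The right-hand side of \eqref{2.4} is then at most
$r\,\Gamma(R_{k+1})$. By \eqref{2.6},
\begin{align}\label{2.7}
\sum_{(W,x)\in\mathcal V_I(R)}[W;\ell_I]\,m_W(x)\,\big(\la x,\xi\ra-1\big)
\leqslant r\,\Gamma(R_{k+1}).
\end{align}
The vertices of height at most $1$ contribute at least $-(a+1)\Gamma(1)$ to
this sum. Every other vertex contributes at least $\la x,\xi\ra-1>0$, since
$[W;\ell_I]\geqslant1$ and $m_W(x)\geqslant1$. By \eqref{2.5} and
\eqref{2.7}, all the heights are at most $R_k$.
\end{proof}

Now let $W$ be a wall which meets $\nu^{-1}(\mC)$. Choose $R$ larger than
the height of some point of $\nu(W)\cap\mC$, and then $\var$ as in Lemma
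\ref{t2.4}. By properness, $\la\nu,\xi\ra$ attains its minimum on
$W\cap\nu^{-1}(\mC^\var)$ at some point $y$. Put $x=\nu(y)$ and
$W'=W(y)\subset W$, and let $\mC_I$ be the face containing $x$.

By (W2), $\nu(W')$ contains a neighborhood of $x$ in $A_{W'}$. Hence the
height has a local minimum at $x$ on the affine space $A_{W'}\cap A_I$, and
so it is constant there. This space has rational direction and $\xi$ is
generic, so the space is a point. By \eqref{2.3},
$(W',x)\in\mathcal V_I(R)$. Lemma \ref{t2.4} shows that $x\in B_{R_*}$,
where $R_*=\max_kR_k$.

Thus every wall meeting $\nu^{-1}(\mC)$ meets the fixed compact set
$\nu^{-1}(B_{R_*})$. In view of (W1), Theorem \ref{t0.3} is proved.\qed

\section{Actions of compact groups: proof of Theorem \ref{t0.1}}\label{s3}

We return to the setting of Theorem \ref{t0.1}. Section \ref{s3.1} converts
monotonicity into the pointwise condition \eqref{0.3}, and Section
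\ref{s3.2} reduces the theorem to the torus case. Section \ref{s3.3} gives
the examples announced in Remark \ref{t0.2}.

Dividing $\omega$ and $\mu$ by $\lambda$, we may assume that $\lambda=1$.
Let $T$ be a maximal torus of $G$, and $\kt_+^*\subset\kt^*\subset\kg^*$ a
closed Weyl chamber.

\subsection{Normalization of the moment map}\label{s3.1}

The next lemma is standard. We include its proof to fix the signs.

\begin{lemma}\label{t3.1}
There is a $G$-invariant $c\in\kg^*$ such that
$\la\mu(y)-c,v\ra=-\la\sigma_y,v\ra$ for all $y\in M$ and $v\in\kt_y$.
\end{lemma}

\begin{proof}
Choose an invariant Hermitian connection on $\det TM$, and let
$2\pi\sqrt{-1}\,\theta$ be its connection form, pulled back to the frame
bundle $P$. Then $-d\theta$ descends to $M$ and represents $c_1(M)$. If
$v\in\kt_y$, then $\theta(v_P)=\la\sigma_y,v\ra$ over $y$.

By \eqref{0.2} and averaging, there is an invariant one-form $\eta$ on $M$
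with $\omega=d(\eta-\theta)$ on $P$. By Cartan's formula and \eqref{0.1},
$$\la c,v\ra:=\la\mu,v\ra-(\eta-\theta)(v_P)$$
is constant on $P$ for each $v\in\kg$. By equivariance, $c$ is
$G$-invariant. Evaluating over a zero of $v_M$ gives the assertion.
\end{proof}

\subsection{Reduction to the maximal torus}\label{s3.2}

Let $\delta$ be the sum of the positive roots. It takes the value $2$ on
each simple coroot. We give coadjoint orbits the symplectic form for which
the inclusion is a moment map. If $x$ is an interior point of $\kt_+^*$,
then the weights of $T$ on $T_x(G\cdot x)$ are the negative roots, since
$\la\cdot,v\ra$ is maximal at $x$ for dominant $v$. Their sum is $-\delta$.

Consider $M'=M\times G\cdot\delta$, with the proper moment map
$$\Phi(z,o)=\mu(z)-c+o .$$
By Lemma \ref{t3.1}, and by the preceding remark transported along the orbit
$G\cdot\delta$, the sum of the weights of $\kt_y$ on $T_yM'$ is
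$-\Phi(y)|_{\kt_y}$ for every $y\in M'$.

Let $Y$ be the inverse image under $\Phi$ of the interior of $\kt_+^*$. This
is the symplectic cross-section of Guillemin and Sternberg \cite{GS} (cf.
\cite{LMTW} for orbifolds). With $\kr=[\kt,\kg]$, the map $\Phi$ is
transversal to $\kt^*$ along $Y$, and the symplectic orthogonal of $T_yY$
is $\kr\cdot y$. The differential of $\Phi$ identifies $\kr\cdot y$
symplectically with the tangent space of the coadjoint orbit at $\Phi(y)$.
Hence $Y$ is a $T$-invariant symplectic suborbifold, and the sum of the
weights on $T_yY$ is $(-\Phi(y)+\delta)|_{\kt_y}$. In other words, the
moment map
$$\nu=\Phi|_Y-\delta$$
satisfies \eqref{0.3}. It is proper over the open convex set on which all
simple coroots are greater than $-2$.

The chamber $\kt^*_+$ is a finite union of cones $\mC$ as in Theorem
\ref{t0.3}: take for the $\ell_i$ the simple coroots together with a
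lattice basis of the center of $\kg$, with all choices of signs for the
latter. By Theorem \ref{t0.3},
\begin{align}\label{3.1}
\text{only finitely many walls of $Y$ meet }\nu^{-1}(\kt_+^*).
\end{align}

\begin{proof}[Proof of Theorem \ref{t0.1}]
Let $z\in M$ be a critical point of $|\mu|^2$. Replacing $z$ by a point of
its orbit, we may assume that $\beta=\mu(z)\in\kt_+^*$. Under the
identification $\kg\simeq\kg^*$, being critical means that $\beta_M(z)=0$.

Since $c$ is central, $\beta-c\in\kt_+^*$, and $\beta-c+\delta$ is interior
to $\kt_+^*$. So $y=(z,\delta)$ belongs to $Y$, and
$$\nu(y)=\beta-c\in\kt_+^*,\qquad\beta\in\kt_y .$$
For the wall $W=W(y)$, this gives $\beta\in\ks_W\cap(A_W+c)$. The direction
of $A_W$ is the orthogonal complement of $\ks_W$, so this intersection is a
single point. By \eqref{3.1}, there are finitely many possibilities for
$\beta$. As $\mu$ is proper, the critical set is compact.

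Let $R$ exceed all critical values of $|\mu|^2$. The normalized gradient
flow of $|\mu|^2$ for an invariant metric identifies
$\{|\mu|^2\geqslant R\}$ equivariantly with
$\{|\mu|^2=R\}\times[R,\infty)$. The remaining assertions follow.
\end{proof}

\subsection{The case of nonpositive first Chern class}\label{s3.3}

Fix an integer $k\geqslant2$, and define vectors of $\Z^2$ by
$$u_0=(1,0),\qquad u_1=(0,1),\qquad u_{i+1}=k\,u_i-u_{i-1}.$$
Two consecutive vectors form a positive basis of $\Z^2$, and all the $u_i$
lie in the cone spanned by $(1,0)$ and $(-1,1)$. Consider the polygon with
inward normals $u_0,u_1,\dots$, whose first edge is a half-line and whose
other edges have lattice length $1$. It is closed, convex and locally
finite. It is thus the moment image of a symplectic toric four-manifold
with proper moment map \cite{KL}.

The spheres over the bounded edges form a basis of the second homology.
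Each has area $1$ and self-intersection $-k$. Hence $b_2=\infty$ and
$c_1=(2-k)[\omega]$. Taking $k=2$, or $k=3$ and rescaling, gives every
$\kappa\leqslant0$ in Remark \ref{t0.2}.

\section{Orbifold K\"ahler--Ricci shrinkers: proof of Theorem \ref{t0.5}}
\label{s4}

Let $(X,g,J,f)$ satisfy \eqref{0.5}, and let $\omega=g(J\cdot,\cdot)$. We
check in Section \ref{s4.1} that $f$ is proper. Parts a) and b) of the
theorem are proved in Sections \ref{s4.2} and \ref{s4.3}.

\subsection{Properness of the potential}\label{s4.1}

The usual soliton identities are local, so they hold on $X$. After adding a
constant to $f$, they read
\begin{align}\label{4.1}
\Scal+|\nabla f|^2=2f,\qquad \mathcal L\Scal=2\Scal-2|\Ric|^2,
\end{align}
where $\mathcal L=\operatorname{div}\nabla-\nabla f\cdot\nabla$ is the
Laplacian of the measure $dm=e^{-f}dv_g$. For manifolds, the following
lemma is due to Cao and Zhou \cite{CZ}. The known arguments (cf. also
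\cite{PRS}, \cite{WW}) carry over, as we now verify.

\begin{lemma}\label{t4.1}
The function $f$ is nonnegative and proper, and $\nabla f$ is complete.
\end{lemma}

\begin{proof}
Fix a regular point $o$. Any regular point is joined to $o$ by a minimizing
geodesic, and such a geodesic stays in the regular part \cite{Bo}. By
\eqref{0.5} and the Riccati equation, the logarithm of the density of $dm$
in polar coordinates at $o$ has second radial derivative at most $-1$. So
$m(X)<\infty$.

Set $\psi=\max(-\Scal,0)$. By \eqref{4.1}, $\mathcal L\psi\geqslant\psi^2/n$
where $\psi>0$. For a compactly supported Lipschitz function
$\varphi\geqslant0$, integration by parts gives
$$\frac1n\int\varphi^6\psi^3\,dm
\leqslant-\int\nabla(\varphi^6\psi)\cdot\nabla\psi\,dm
\leqslant9\int\varphi^4\psi^2|\nabla\varphi|^2\,dm .$$
By H\"older's inequality,
$\int\varphi^6\psi^3\,dm\leqslant(9n)^3\int|\nabla\varphi|^6\,dm$. Since $X$
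is complete and $m(X)<\infty$, we conclude that $\psi=0$.

Now \eqref{4.1} gives $|\nabla f|\leqslant\sqrt{2f}$. Thus $\sqrt{2f}$ is
$1$-Lipschitz, and $\nabla f$ has linear growth and is complete.

Let $\gamma:[0,l]\to X$, $l\geqslant2$, be a unit speed minimizing geodesic
from $o$ to a regular point $x$. Put $\varphi(t)=\min(t,1,l-t)$. The second
variation formula and \eqref{0.5} give
$$2(2n-1)\geqslant\int_0^l\varphi^2\Ric(\dot\gamma,\dot\gamma)\,dt
=l-\frac43+2\int_0^l\varphi\varphi'\,(f\circ\gamma)'\,dt .$$
The last term is at least $-\sqrt{2f(o)}-\sqrt{2f(x)}-2$. Hence
$\sqrt{2f(x)}\geqslant l-C$, with $C$ independent of $x$. By density of the
regular points, $f$ is proper.
\end{proof}

\subsection{Proof of Theorem \ref{t0.5} a)}\label{s4.2}

By \eqref{0.5}, $\nabla^2f$ is $J$-invariant. So $J\nabla f$ is a real
holomorphic Killing field. Its flow preserves the proper function $f$, and
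lifts to isometries of the frame bundle. The closure of this flow is
therefore a compact torus $T$, which acts on $X$ preserving $g$, $J$ and
$f$. We have $J\nabla f=\xi_X$ for a generic $\xi\in\kt$.

Equation \eqref{0.5} says that $\omega/2\pi$ is the Chern form of the
$T$-invariant metric $e^{-f}\det g$ on the orbifold line bundle $\det TX$.
As in the proof of Lemma \ref{t3.1}, with $\eta=0$, the formula
$\la\nu,v\ra=-\theta(v_P)$ defines a moment map for $\omega/2\pi$ which
satisfies \eqref{0.3}. The function $H=\la\nu,\xi\ra$ differs from $f/2\pi$
by a constant.

By Lemma \ref{t4.1}, Theorem \ref{t0.4} applies. So the critical set of $f$
is compact, and $X$ has finite topological type. At a critical point, the
eigenvalues of $\nabla^2f$ are the numbers $2\pi\la\alpha,\xi\ra$, each
counted twice, where $\alpha$ runs over the weights. Taking the trace of
\eqref{0.5}, we find
$$2n-\Scal|_F=4\pi\la\sigma_F,\xi\ra=-4\pi H(F).$$
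Thus \eqref{0.6} and its equality case follow from Theorem \ref{t0.4}.\qed

\subsection{Proof of Theorem \ref{t0.5} b)}\label{s4.3}

Once the critical set is known to be compact, we follow the strategy of Sun
and Zhang \cite[\S 3]{SZ}, carried out here on a K\"ahler cut \cite{BGL}.
We use two classical results.
\begin{itemize}
\item Baily's theorem \cite{Ba}: if a compact complex orbifold has an
orbifold line bundle of positive curvature, then its underlying space is
projective, and the bundle defines an ample $\Q$-Cartier class.
\item The basepoint-free theorem \cite[Theorem 3.3]{KM}: if
$(\ov X,\ov\Delta)$ is a projective klt pair, $D$ is a nef Cartier divisor,
and $kD-(K_{\ov X}+\ov\Delta)$ is ample for some $k>0$, then $D$ is
semiample.
\end{itemize}
Recall also that the underlying space of a complex orbifold, with its branch
divisor, is a klt pair. If $X$ is compact, Baily's theorem proves b) with
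$V$ a point. We assume from now on that $X$ is noncompact.

\emph{Step 1: a circle action.} For $v\in\kt$, the field $-Jv_X$ is a
positive multiple of the gradient of $\la\nu,v\ra$, and it commutes with
$\nabla f=-J\xi_X$. Let $R$ exceed the critical values of $f$. The flow of
$\nabla f$ identifies $\{f\geqslant R\}$ with $\{f=R\}\times[0,\infty)$.
Let $s$ be the second coordinate. The function $ds(-Jv_X)$ does not depend
on $s$, and $\{f=R\}$ is compact. So for $v$ near $\xi$,
$$\tfrac12\leqslant ds(-Jv_X)\leqslant2\quad\text{on }\{f\geqslant R\}.$$
For such $v$, the field $-Jv_X$ is complete. Its forward trajectories
starting in $\{f\geqslant R\}$ tend to infinity, and all its backward
trajectories enter $\{f\leqslant R\}$. In particular, $\la\nu,v\ra$ is
bounded below. Writing $v=(v-\tau\xi)+\tau\xi$ with $\tau>0$ small, we see
that $\la\nu,v\ra$ is also proper.

Choose such a $v$ rational, and rescale it so that $v\in\Lambda$. It
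generates a circle action which extends to a holomorphic $\C^*$-action.
Put $u=\la\nu,v\ra$.

\emph{Step 2: compactification.} Let $\C^*$ act on $X\times\C$, with weight
$1$ on $\C$. The moment map is $u+\pi|z|^2$. Let $X_0\subset\{f<R\}$ be the
compact set of points whose forward trajectory under $-Jv_X$ is bounded.
Let $k>\max_{\{f\leqslant R\}}u$ be an integer.

By Step 1, $k$ is a regular value of $u+\pi|z|^2$. A $\C^*$-orbit meets the
level $k$ if and only if it is not contained in $X_0\times\{0\}$, and then
it meets this level in one circle orbit. Hence the K\"ahler reduction at
level $k$ is the compact complex orbifold
$$\ov X=\big((X\times\C)\setminus(X_0\times\{0\})\big)/\C^*,$$
which does not depend on $k$. Let $D\subset\ov X$ be the orbifold divisor
$\{z=0\}$. Then $\ov X\setminus D=X$.

Let $\ov\Delta$ be the branch divisor of $\ov X$. The bundles
$\det T(X\times\C)$ and $T\C$ descend to $-(K_{\ov X}+\ov\Delta)$ and to $D$
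respectively. Equip the pull-back of $\det TX$ to $X\times\C$ with the
metric $e^{-f-\pi|z|^2}\det g$, and twist the action by the character of
weight $k$. This bundle has positive curvature, and its moment map is
$u+\pi|z|^2-k$. It descends to an orbifold line bundle on $\ov X$ of class
$$L_k=-(K_{\ov X}+\ov\Delta)+(k-1)D,$$
whose Chern form is the reduced K\"ahler form. By Baily's theorem, $\ov X$
is projective, and $L_k$ is ample for all large $k$. In particular, $X$ is
quasi-projective.

\emph{Step 3: the fibration.} The class $D=\lim L_k/k$ is nef. Since $L_k$
is ample, the basepoint-free theorem shows that a Cartier multiple of $D$
is semiample. We obtain a $T$-equivariant morphism $\ov\pi:\ov X\to\ov V$
onto a normal projective variety, with
$\ov\pi_*\mO_{\ov X}=\mO_{\ov V}$, such that a multiple of $D$ is the
pull-back of an effective ample divisor $D'$.

The variety $V=\ov V\setminus D'$ is affine, and $\ov\pi^{-1}(V)=X$. The
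restriction $\pi:X\to V$ is projective, and $-(K_X+\Delta)=L_k|_X$ is
$\pi$-ample.

Finally, let $\phi\neq0$ be a regular $T$-eigenfunction on $V$, viewed on
$X$. Then $(\nabla f)\phi=\kappa\phi$ with $\kappa\in\R$. The backward
trajectories of $\nabla f$ are bounded, so $\kappa\geqslant0$. If
$\kappa=0$, then $\phi$ is constant along the trajectories. Its modulus
then attains its maximum on the compact set $\{f\leqslant R\}$, and $\phi$
is constant. This finishes the proof of Theorem \ref{t0.5}.\qed

\end{document}
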